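\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathsf{E}}

\title{Every acknowledgement-based protocol is transient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Messages arrive at a shared channel at Poisson rate~$\lambda$. Each is resent, according to an arbitrary random schedule, until it is the only message sent in its slot.
We prove that for every such protocol and every~$\lambda>0$, the backlog at time~$t$ is almost surely~$\omega(\log t)$.
In particular, the system is empty only finitely many times.
MacPhee asked whether some backoff protocol is recurrent at a positive rate. The answer is negative even for general acknowledgement-based protocols, whose transience was known only for~$\lambda\geq 0.531$.
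\end{abstract}

\section{Introduction}

Consider a channel that operates in slots~$1,2,\ldots$ and is initially empty.
At the start of every slot, an independent Poisson number of messages with mean~$\lambda$ is born.
A message that is sent alone in a slot is \emph{delivered} and leaves. Messages that are sent together collide and stay.
In an \emph{acknowledgement-based} protocol, a message has no global clock and learns only whether its own attempts succeeded.
Until it leaves it hears of nothing but failures, so it can make all of its random choices at birth.
A protocol is therefore a distribution of a \emph{schedule}~$S\subseteq\{0,1,2,\ldots\}$. Every message draws its own schedule independently, and a message born in slot~$b$ is sent in the slots of~$b+S$ until it is delivered.
The distribution may depend on~$\lambda$.
\emph{Backoff} protocols are the special case in which the gaps between attempts are independent and geometric.

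Let~$B_t$ be the \emph{backlog}, the number of messages born by slot~$t$ and not delivered by its end.
A protocol is \emph{recurrent} if almost surely~$B_t=0$ infinitely often, and \emph{transient} if almost surely this happens only finitely often.
We show that no choice of schedules gives recurrence, however light the traffic.

\begin{theorem}\label{main}
For every acknowledgement-based protocol, every~$\lambda>0$ and every~$C>0$, all sufficiently large~$t$ satisfy
\[
\Pr\left(B_t\leq C\log t\right)\leq t^{-C}.
\]
\end{theorem}

By the Borel--Cantelli lemma,~$B_t/\log t\to\infty$ almost surely. Thus every protocol is transient at every positive rate.

The model goes back to Kelly~\cite{Kel85}.
Kelly and MacPhee~\cite{KM87} determined when only finitely many messages are ever delivered, which is the case for every backoff that is slower than exponential.
Aldous~\cite{Ald87} proved that binary exponential backoff is transient at every rate.
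MacPhee~\cite{Mac87} asked whether any backoff protocol is recurrent at some positive rate.
Goldberg, Jerrum, Kannan and Paterson~\cite{GJKP04} proved transience for all backoff protocols when~$\lambda\geq0.42$, and for all acknowledgement-based protocols when~$\lambda\geq0.531$.
The closest work to ours is by Goldberg and Lapinskas. They proved transience at every rate for a large family of backoff protocols~\cite{GL23}, and recently proved Aldous's conjecture that no backoff protocol is \emph{positive} recurrent~\cite{GL26}.
That theorem leaves open null recurrence, in which the system keeps emptying but takes infinite expected time to do so. It also does not apply to general schedules.
Theorem~\ref{main} removes both restrictions.
The absence of a clock is essential: with one, every rate below~$1/e$ can be served with constant expected delay~\cite{GMPS00}.

Excluding null recurrence calls for a different kind of estimate.
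To exclude positive recurrence it suffices to find long delays at infinitely many time scales, however sparse.
For transience we must also keep the system from emptying between those scales.

Our approach resembles Zamir's algorithmic reversal of Jensen's inequality~\cite{Zam22}, which builds on the restart strategies of~\cite{LSZ93}.
He showed that a procedure taking expected time~$e^X$ given~$X$ can be truncated and restarted so that it takes time~$O(e^{\E[X]})$.
A similar situation arises in the task of jamming the channel.
We identify a random set~$X$ of slots such that the channel jams if newly arrived messages happen to collide in all of them.
Given~$X$, this takes~$e^{\Theta(|X|)}$ tries.
We do not control the expectation of that quantity, but we can make~$\E|X|$ a small multiple of~$\log t$.
Cutting time into truncated trials, each with a fresh~$X$, then produces a jam well before time~$t$.
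The bound on~$\E|X|$ also has a step that resembles Zamir's way of finding a good threshold by integrating a tail.

Two ingredients are borrowed from the literature on contention resolution.
Counting attempts as if no message ever left is the externally jammed channel of~\cite{KM87,Ald87}, refined in~\cite{GL23,GL26}.
Blocking a message with newborn messages alone appears in~\cite{GL23}, where it is credited to the authors of~\cite{GJKP04}.
To handle arbitrary schedules we add a dichotomy from additive combinatorics. Either schedules have small sumsets, and then messages block each other cheaply, or they do not, and then a jam sustains itself.

\subsection{Preliminaries}
We write~$\log$ for the base two logarithm. Intervals are sets of integers, and~$A\pm B$ denotes a sumset or a difference set.
The \emph{attempts} of a message are the slots of~$b+S$, whether or not it is still waiting at those times.

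\begin{lemma}[Monotonicity]\label{mono}
Adding messages to the system never makes an existing message leave earlier.
\end{lemma}
\begin{proof}
By induction on the slot, every message waiting in the smaller system is waiting in the larger one. Indeed, if such a message is sent alone in the larger system, then it is also sent alone in the smaller one.
\end{proof}

We use the following standard facts.
\begin{itemize}
\item \emph{Chernoff bounds.} A Poisson or binomial variable with mean~$\mu$ is at most~$\mu/2$ with probability at most~$e^{-\mu/8}$. It is at least~$z\geq e^2\mu$ with probability at most~$e^{-z}$.
\item \emph{Finner's inequality}~\cite{Fin92}; see also~\cite{GLSS15}. Let~$f_1,\ldots,f_m$ be non-negative functions of independent random variables, each variable affecting at most~$k$ of the functions. Then~$\E[\prod_j f_j]\leq\prod_j\E[f_j^k]^{1/k}$.
\item \emph{The Pl\"unnecke--Ruzsa inequality}~\cite{Pet12}. If~$A,Z\subset\mathbb{Z}$ are finite and non-empty and~$|A+Z|\leq\kappa|A|$, then~$|Z+Z+Z-Z-Z-Z|\leq\kappa^6|A|$.
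\item \emph{Mecke's formula}~\cite[Chapter 4]{LP17}. Suppose a Poisson process has intensity~$\mu<\infty$ on some region. The expected number of sets of~$r$ of its points in that region having a given property is~$\mu^r/r!$ times the probability that~$r$ new points, drawn independently from the normalized intensity on the region and added to the process, have the property.
\end{itemize}

\section{Proof of Theorem~\ref{main}}

We first set up two tools.

If~$S$ is almost surely empty then nothing is delivered and the theorem is immediate. Otherwise, let~$a$ be the smallest integer with~$\Pr(a\in S)>0$.
Color each message red, green or blue uniformly at random. The colors form independent Poisson processes of rate~$\rho:=\lambda/3$.
A slot~$s>a$ is \emph{covered} if at least two red messages born in slot~$s-a$ have~$a$ in their schedules.
These messages make their first attempt in~$s$, so nothing is delivered in a covered slot.
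Slots are covered independently, each with the same probability~$2^{-\beta}$, where~$0<\beta<\infty$.

\begin{lemma}[Restarts]\label{restart}
Let~$X$ be a random finite set of slots larger than~$a$, independent of the red messages.
All of~$X$ is covered with probability at least~$2^{-\beta\E|X|}$.
Hence~$n$ independent repetitions, each with its own~$X$, all fail with probability at most~$\exp(-n2^{-\beta\E|X|})$.
\end{lemma}
\begin{proof}
The probability of success is~$\E[2^{-\beta|X|}]$, and Jensen's inequality applies.
\end{proof}

Keeping~$X$ fixed between repetitions would need~$\E[2^{\beta|X|}]$ of them in expectation. Redrawing it moves the expectation into the exponent.
The second tool also works with the expectation of a logarithm, this time to choose a threshold.

\begin{lemma}[Thresholds]\label{threshold}
Let~$\Phi_1,\Phi_2,\ldots$ be independent, identically distributed subsets of a finite set~$U$. Let~$n'\geq1$ be an integer and~$n''>n'$ a real number.
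There is an integer~$N\in[n',n'']$ such that the expected number of elements lying in exactly one of~$\Phi_1,\ldots,\Phi_N$ is at most~$|U|/\ln(n''/n')$.
\end{lemma}
\begin{proof}
Fix an element that lies in~$\Phi_1$ with probability~$g>0$, and let~$\tau_1<\tau_2$ be the first two indices of sets containing it.
It lies in exactly one of the first~$\lfloor z\rfloor$ sets if and only if~$\tau_1\leq z<\tau_2$. We have
\[
\int_1^\infty\Pr(\tau_1\leq z<\tau_2)\frac{dz}{z}
=\E\left[\ln\frac{\tau_2}{\tau_1}\right]
\leq\sum_{N\geq1}\frac{Ng(1-g)^{N-1}}{N}=1 .
\]
Sum over the elements. Since~$\int_{n'}^{n''}dz/z=\ln(n''/n')$, some real~$z$ between~$n'$ and~$n''$ satisfies the bound. Take~$N=\lfloor z\rfloor$.
\end{proof}

Call~$t$ \emph{calm} if~$\Pr(B_t\leq C\log t)>t^{-C}$.
We assume that there are infinitely many calm times and derive a contradiction.
The following constants are fixed in the order listed:
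\begin{gather*}
c:=\frac1{4\beta},\qquad \theta:=\frac{\rho c}{4},\qquad \delta:=\frac{\rho c}{16},\qquad D:=3(C+4),\qquad
K:=\left\lceil\max\left(c,\frac{16D}{\rho}\right)\right\rceil,\\
\gamma:=\frac{\delta}{2K},\qquad
M_0:=\left\lceil\frac{3(\rho K+D+1)}{\gamma}\right\rceil,\qquad
M:=\left\lceil\max\left(\frac3\theta,\frac{16(M_0+\rho K+D+1)}{\rho}\right)\right\rceil .
\end{gather*}
Next we fix a sufficiently large integer~$L_0$, depending only on these constants and on the protocol.
Finally, we take a calm~$t$ that is sufficiently large compared with~$L_0$, and set
\[
\ell:=\lceil\log t\rceil,\qquad T_L:=\ell\cdot2^L .
\]
A \emph{level} is an integer~$L\geq L_0$ with~$T_L\leq t/2$.
Estimates that hold for all large~$L$ are used at all levels without further comment.

\subsection{At a calm time, few schedules can be trapped}

\begin{definition}
A schedule~$S$ is \emph{$L$-trappable} if there is a set~$Q$ of at most~$L^2$ integers, all at least~$-T_L$, with the following property for every~$b>T_L$.
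In the system consisting of one message with birth~$b$ and schedule~$S$, together with the red and green messages born in~$b+Q$, that message is still waiting after slot~$b+T_L$ with probability at least~$2^{-L/4}$.
\end{definition}

This property depends only on~$S\cap[0,T_L]$ and, by translation invariance, not on~$b$.
We fix a set~$Q(S)$ for each trappable schedule.

\begin{lemma}\label{fewtraps}
At every level~$L$, we have~$\Pr(S\text{ is $L$-trappable})<1/16$.
\end{lemma}
\begin{proof}
Suppose not, and let~$n:=\lfloor T_L/(2L^4)\rfloor$.
The number of blue messages with trappable schedules born in~$(t-T_L,t]$ is Poisson with mean at least~$\rho T_L/16\geq2n$.
It is at least~$n$ except with probability~$e^{-\rho T_L/128}\leq e^{-(C+1)\ell}$.
In that case choose~$n$ of these messages at random. They are independent, and the birth of each is uniform in the interval and independent of its schedule.

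Examine them in turn.
The sets~$b+Q(S)$ of the earlier messages contain at most~$nL^2$ slots in total.
Given the schedule of the next message, at most~$nL^4\leq T_L/2$ choices of birth make its set meet them.
When its set is disjoint from them, the red and green messages born in it are independent of everything examined so far.
By Lemma~\ref{mono},~$B_t$ therefore dominates a binomial variable with~$n$ trials and success probability~$2^{-L/4-1}$.
The mean of this variable is at least~$\ell2^{3L/4}/(8L^4)\geq8(C+1)\ell$.
Altogether~$\Pr(B_t\leq C\ell)\leq2e^{-(C+1)\ell}\leq t^{-C}$, so~$t$ is not calm.
\end{proof}

\begin{corollary}\label{many}
At every level~$L$, we have~$\Pr(|S\cap[0,T_L]|\geq cL)\geq15/16$. Moreover,~$\E|S|=\infty$.
\end{corollary}
\begin{proof}
A message with fewer than~$cL$ attempts up to age~$T_L$ has all of them covered with probability at least~$2^{-\beta cL}=2^{-L/4}$.
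Its schedule is thus trappable with~$Q=(S\cap[0,T_L])-a$.
The second claim follows because arbitrarily large calm times have arbitrarily large levels.
\end{proof}

\subsection{Schedules with small sumsets can be trapped}

Let the \emph{truncated schedule}~$S_L$ consist of the first~$KL$ elements of~$S\cap[0,T_L]$, or of all of them if there are fewer.
By Corollary~\ref{many},
\begin{equation}\label{mean}
cL/2\leq\E|S_L|\leq KL .
\end{equation}
A level is \emph{heavy} if~$\E|S_L|\geq KL/2$, and \emph{light} otherwise.

For a set of slots~$Z$, the set~$Z-S_L$ consists of the births for which a truncated schedule meets~$Z$.
The next lemma says that at a light level, many different messages meet~$Z$.
Otherwise, the attempts of a typical message lie in a few translates of one small set, and we can fill those translates with messages that block each other.

\begin{lemma}\label{expand}
If~$L$ is a light level and~$Z\subset\mathbb{Z}$ is finite with~$|Z|\geq L/M$, then~$\E|Z-S_L|\geq ML$.
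\end{lemma}
\begin{proof}
Suppose that~$\E|Z-S_L|<ML$. Call a schedule \emph{compact} if
\[
cL\leq|S\cap[0,T_L]|<KL\qquad\text{and}\qquad|Z-S_L|\leq8ML .
\]
For a compact schedule,~$S_L=S\cap[0,T_L]$.
By Corollary~\ref{many} and two applications of Markov's inequality,~$S$ is compact with probability at least~$1-\frac1{16}-\frac12-\frac18>\frac14$.
We show that every compact schedule is trappable, which contradicts Lemma~\ref{fewtraps}.

\paragraph{Structure.}
Let~$H:=Z-Z$, so~$H=-H$.
Applying the Pl\"unnecke--Ruzsa inequality with~$A=-S_L$ for one compact schedule gives
\[
|H+H+H|\leq hL,\qquad\text{where } h:=K(8M/c)^6 .
\]
We now use Ruzsa's covering argument~\cite[Chapter 2]{TV06}, in order of age.
Scan the elements of a compact~$S_L$ in increasing order. Declare~$v$ an \emph{anchor} if~$Z-v$ is disjoint from~$Z-x$ for all earlier anchors~$x$.
The anchors give disjoint translates of~$Z$ inside~$Z-S_L$, so there are at most~$J:=8M^2$ of them.
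Every~$v\in S_L$ lies in~$x+H$ for some anchor~$x\leq v$.

\paragraph{Choosing the blockers.}
Let~$u:=J^3h$ and~$\xi:=1/(8\beta)$. Choose~$n_1\geq1$ with~$Ke^{-n_1/u}\leq\xi/2$, and let~$n_2:=2n_1e^{2u/\xi}$.
Starting from~$y_0:=0$, define for~$i=1,\ldots,2J$
\[
\pi_i:=\frac{2^{-y_{i-1}-1}}{10},\qquad
k_i:=\left\lceil\max\left(8n_2\log\frac2{\pi_i},\ \frac{n_2}{\rho c}\right)\right\rceil,
\]
and choose~$y_i>y_{i-1}$ so large that~$\Pr(|S|\geq k_i>|S\cap[0,y_i]|)\leq1/40$.
None of these numbers depends on~$t$,~$L$ or~$Z$.
We may thus assume that~$\min(L,cL)\geq k_i$ and~$T_L\geq y_i+a$ for all~$i$.

The anchors of a compact schedule meet at most half of the~$2J$ intervals~$(y_{i-1},y_i]$.
So for some~$i$, with probability at least~$1/8$ the schedule is compact and has no anchor in~$(y_{i-1},y_i]$.
Write~$y,k,\pi$ for~$y_i,k_i,\pi_i$.
With probability at least~$\frac18-\frac1{40}=\frac1{10}$ we also have~$|S\cap[0,y]|\geq k$.
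There are at most~$2^{y_{i-1}+1}$ possibilities for the set of anchors in~$[0,y_{i-1}]$.
Hence there is one set~$A_0$, with~$|A_0|\leq J$, such that the family
\[
\mathcal{P}:=\{S:\ S\cap[0,y]\subseteq V,\ |S\cap[0,y]|\geq k\},\qquad V:=(A_0+H)\cap[0,y],
\]
has probability at least~$\pi$.

\paragraph{The trap.}
Fix a compact schedule~$S^*$ with anchor set~$A^*$, and measure time from the birth of a \emph{target} message with this schedule.
Let
\[
F:=S^*\cap[0,T_L],\qquad Y:=F-V,\qquad U:=Y+V .
\]
Then~$F\subseteq U\subseteq A^*-A_0+A_0+(H+H+H)$, and so~$cL\leq|F|\leq|Y|\leq|U|\leq uL$.

A \emph{blocker} is a message whose birth is uniform in~$Y$ and whose schedule is independently drawn conditioned on~$\mathcal{P}$.
Its \emph{footprint} is the set of its attempts up to age~$y$, which is a subset of~$U$.
Since~$f-V\subseteq Y$ for every~$f\in F$, each slot of~$F$ lies in the footprint with probability at least~$k/|Y|\geq k/(uL)$.

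Given~$N$ independent blockers, let~$X$ consist of the slots that lie in exactly one footprint and the slots of~$F$ that lie in none.
Apply Lemma~\ref{threshold} with~$n'=\lceil n_1L/k\rceil\leq2n_1L/k$ and~$n''=n_2L/k$. It gives an~$N$ between them for which
\[
\E|X|\leq\frac{uL}{\ln(n_2/2n_1)}+KL\,e^{-Nk/(uL)}\leq\xi L .
\]
If all of~$X$ is covered, then the target is not delivered within~$F$ and no blocker is delivered within its footprint.
Indeed, consider the first slot in which this fails.
It is not in~$X$, so it belongs to at least two sets among~$F$ and the footprints.
Each of these sets is an initial segment of the attempts of its owner, so both owners are still waiting, and they collide.

It remains to find the blockers.
The number of green messages born in~$Y$ with schedules in~$\mathcal{P}$ is Poisson with mean~$\nu\geq\rho\pi cL$, and~$\nu/N\geq\pi$ by the choice of~$k$.
Writing it as a sum of~$N$ independent Poisson variables, we see that it is at least~$N$ with probability at least
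\[
(1-e^{-\nu/N})^N\geq(\pi/2)^N\geq2^{-L/8}.
\]
On this event,~$N$ of these messages chosen at random are independent blockers.
By Lemma~\ref{restart}, the set~$X$ is then covered with probability at least~$2^{-\beta\xi L}=2^{-L/8}$.
All the messages used are born in~$Q:=Y\cup(U-a)$.
This set has at most~$2uL\leq L^2$ elements, all at least~$-y-a\geq-T_L$.
Hence~$S^*$ is~$L$-trappable.
\end{proof}

\subsection{Few slots have to be covered to sustain a jam}

Call~$[1,2T_{L_0}]$ the \emph{opening}. For each level~$L$, call~$I_L:=(2T_L,4T_L]$ an \emph{epoch}.
The opening and the epochs are disjoint, and together they contain~$[1,t]$.

A message with birth~$b$ and schedule~$S$ is \emph{counted} at a slot~$s\in I_L$ if~$s-b\in S_L$.
This does not depend on whether it was already delivered.
Such a message has at most~$KL$ attempts up to~$s$, and they all lie in~$(T_L,4T_L]$.
The number of messages of a given color counted at~$s$ is Poisson with mean~$\rho\E|S_L|$.

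A slot~$s\in I_L$ is \emph{thin} if fewer than~$\theta L$ green messages are counted at it.
Slots of the opening are not thin.
By~\eqref{mean} and the Chernoff bound,
\begin{equation}\label{thin}
\Pr(s\text{ is thin})\leq e^{-\delta L},\qquad\text{and at a heavy level}\qquad\Pr(s\text{ is thin})\leq e^{-\rho KL/16}\leq e^{-DL}.
\end{equation}
At light levels we cannot afford to cover all thin slots.
We instead allow deliveries in them, and show that these deliveries rarely endanger other slots.
Truncation limits how much thin slots can cluster.

\begin{lemma}\label{cluster}
A fixed set~$W\subseteq I_L$ contains at least~$m$ thin slots with probability at most~$\exp(|W|e^{-\delta L/2}-\gamma m)$.
\end{lemma}
\begin{proof}
The numbers of green messages with each birth and each truncated schedule are independent. Each of them affects at most~$KL$ slots of~$W$.
Let~$f_s=e^\gamma$ if~$s$ is thin and~$f_s=1$ otherwise.
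By Finner's inequality and~\eqref{thin},
\[
\E\Big[\prod_{s\in W}f_s\Big]\leq\left(1+e^{\gamma KL}e^{-\delta L}\right)^{|W|/(KL)}\leq\exp\left(|W|e^{-\delta L/2}\right).
\]
The claim follows from Markov's inequality.
\end{proof}

For~$W\subseteq(T_L,4T_L]$, obtain~$W^+$ from~$W$ by adding, for every~$z\in W$, all attempts up to~$z$ of the blue messages counted at~$z$.

\begin{definition}\label{baddef}
A set~$W\subseteq(T_L,4T_L]$ is \emph{bad} for level~$L$ if at least one of the following holds.
\begin{enumerate}
\item[(a)] The set~$W^+$ contains at least~$M_0L$ thin slots.
\item[(b)] For some light level~$j\in\{L-1,L\}$, there is a set~$Z\subseteq W\cap I_j$ of at least~$\theta L/3$ thin slots such that fewer than~$M_0L$ blue messages are counted at some slot of~$Z$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{bad}
A fixed set~$W\subseteq(T_L,4T_L]$ with~$|W|\leq L^3$ is bad with probability at most~$e^{-(\rho K+D)L}$.
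\end{lemma}
\begin{proof}
Except with probability~$L^3e^{-L^2}$, at most~$L^2$ blue messages are counted at each slot of~$W$, and then~$|W^+|\leq L^7$.
The set~$W^+$ depends only on blue messages, thinness depends only on green messages, and~$W^+$ meets only epochs of levels~$L-2,L-1,L$.
Apply Lemma~\ref{cluster} to each of these epochs with~$m=M_0L/3$. It follows that
\[
\Pr(\text{(a) holds})\leq L^3e^{-L^2}+3e^{1-(\rho K+D+1)L}.
\]

If (a) fails, then~$W$ has fewer than~$M_0L$ thin slots.
Condition on any outcome of the green messages with this property.
There are at most~$2^{M_0L}$ candidates for~$Z$ in (b), and each has~$|Z|\geq j/M$.
By Lemma~\ref{expand}, the number of blue messages counted at some slot of~$Z$ is Poisson with mean
\[
\rho\,\E|Z-S_j|\geq\rho Mj\geq\rho ML/2\geq2M_0L .
\]
So the probability that (b) holds and (a) fails is at most~$2^{M_0L}e^{-\rho ML/16}\leq e^{-(\rho K+D+1)L}$.
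Adding the two bounds proves the lemma.
\end{proof}

We can now say which slots need to be covered.

\begin{definition}
A slot~$s>a$ of the opening is \emph{risky} if fewer than two green messages have an attempt in~$s$.
A slot~$s\in I_L$ is \emph{risky} if~$L$ is heavy and~$s$ is thin, or if there is a set~$\Gamma$ of~$\lceil\theta L\rceil$ green messages counted at~$s$ whose attempts up to~$s$ form a set~$W(\Gamma)$ that is bad for level~$L$.
\end{definition}

Whether~$s$ is risky depends only on the green and blue messages born by slot~$s$.

\begin{lemma}\label{risky}
A slot of~$I_L$ is risky with probability at most~$2e^{-DL}$.
\end{lemma}
\begin{proof}
The first alternative is handled by~\eqref{thin}.
For the second, let~$r:=\lceil\theta L\rceil$ and~$\mu:=\rho\E|S_L|\leq\rho KL$, and note that~$|W(\Gamma)|\leq rKL\leq L^3$.
Adding green messages only removes thin slots, so it cannot make a fixed set bad.
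By Mecke's formula and Lemma~\ref{bad}, the expected number of sets~$\Gamma$ with~$W(\Gamma)$ bad is at most
\[
\frac{\mu^r}{r!}\,e^{-(\rho K+D)L}\leq e^{\mu}e^{-(\rho K+D)L}\leq e^{-DL}.\qedhere
\]
\end{proof}

The following lemma is deterministic. It rests on the fact that a slot delivers at most one message.

\begin{lemma}\label{jam}
Let~$\tau\leq t$. If all risky slots up to~$\tau$ are covered, then every delivery up to~$\tau$ takes place in a thin slot.
\end{lemma}
\begin{proof}
Let~$s\leq\tau$ be the first slot that has a delivery and is not thin.
It is not covered, and hence not risky.
If~$s$ is in the opening, then nothing was delivered before it and two green messages collide in it, which is impossible.

So~$s\in I_L$ for some level~$L$.
Choose a set~$\Gamma$ of~$r=\lceil\theta L\rceil$ green messages counted at~$s$. The set~$W:=W(\Gamma)$ is not bad.
At least~$r-1$ messages of~$\Gamma$ were delivered before~$s$, in distinct slots of~$W$.
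These slots are thin by the minimality of~$s$. They are not covered, so they are not risky, and therefore they belong to light levels.
At least~$(r-1)/2\geq\theta L/3$ of them lie in a single epoch~$I_j$ with~$j\in\{L-1,L\}$. Let~$Z$ be the set of those slots.

Since (b) fails, at least~$M_0L$ blue messages are counted at slots of~$Z$.
In each slot of~$Z$ a green message was sent alone, so every blue message counted there had been delivered earlier.
These deliveries took place in distinct slots of~$W^+$, which are again thin by the minimality of~$s$.
Hence (a) holds, a contradiction.
\end{proof}

\subsection{Restarting until the channel jams}

Let~$L_1:=\lfloor\ell/3\rfloor$ and~$R:=4T_{L_1}=O(t^{1/3}\log t)$. Let~$X$ be the set of risky slots in~$[1,R]$.

\begin{lemma}\label{cost}
$\E|X|\leq\ell/(4\beta)$.
\end{lemma}
\begin{proof}
The number of green messages with an attempt in slot~$s$ is Poisson with mean~$\rho\E|S\cap[0,s-1]|$.
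By Corollary~\ref{many}, this mean tends to infinity with~$s$.
The opening has~$2^{L_0+1}\ell$ slots and~$L_0$ is fixed, so it contributes~$o(\ell)$ to~$\E|X|$ as~$t\to\infty$.
By Lemma~\ref{risky}, the epochs contribute at most
\[
\sum_{L\geq L_0}2T_L\cdot2e^{-DL}=4\ell\sum_{L\geq L_0}(2e^{-D})^L\leq\frac{\ell}{8\beta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Start a \emph{trial} after each of the slots~$0,R,2R,\ldots$ up to~$t/2$. There are at least~$\sqrt t$ trials.
A trial is the system of all messages born after its start.
Its opening, epochs, thin slots and risky slots are defined with time measured from that start.
By Lemma~\ref{mono},~$B_t$ is at least the backlog of any trial at the actual time~$t$.

A trial \emph{succeeds} if all the risky slots among its first~$R$ slots are covered.
This depends only on the messages born in those~$R$ slots, so trials succeed independently.
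By Lemmas~\ref{restart} and~\ref{cost}, they all fail with probability at most
\[
\exp\left(-\sqrt t\cdot2^{-\ell/4}\right)\leq\exp\left(-t^{1/4}/2\right).
\]

After its first~$R$ slots a trial is in levels~$L>\ell/3$. There we can use union bounds over all trials.
\begin{itemize}
\item By Lemma~\ref{risky}, no trial has a risky slot after its first~$R$ slots and up to time~$t$, except with probability~$t^2\cdot2e^{-D\ell/3}\leq2t^{-C-2}$.
\item A trial has at most~$\ell$ such epochs, each of at most~$t$ slots. By Lemma~\ref{cluster}, each contains fewer than~$t/\ell^2$ thin slots, except with probability~$\exp(te^{-\delta\ell/6}-\gamma t/\ell^2)\leq e^{-\sqrt t}$.
\item At least~$\lambda t/4$ messages are born in each trial by time~$t$, except with probability~$e^{-\lambda t/16}$ per trial.
\end{itemize}
Suppose that none of these exceptions occurs and that some trial succeeds.
By Lemma~\ref{jam}, that trial delivers at most~$R+t/\ell$ messages by time~$t$. Therefore
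\[
B_t\geq\lambda t/4-R-t/\ell>C\log t .
\]
We conclude that
\[
\Pr(B_t\leq C\log t)\leq e^{-t^{1/4}/2}+2t^{-C-2}+t\ell e^{-\sqrt t}+te^{-\lambda t/16}<t^{-C},
\]
which contradicts the choice of~$t$ as a calm time.
\end{proof}

\section{Conclusions and Open Problems}

Every acknowledgement-based protocol is transient at every positive arrival rate.
For the backlog to have a polynomially large chance of being logarithmic at time~$t$, messages must retry often and their schedules must spread out.
Those same properties let a jam start with probability~$t^{-1/4}/2$, and time~$t$ leaves room for many independent trials.
The time from which our bound holds depends on the protocol, through the ages~$y_i$ and the growth of~$\E|S\cap[0,s]|$.

\subsection{The growth of the backlog}
Theorem~\ref{main} gives a superlogarithmic backlog, but not a linear one.
In particular, we do not determine whether a protocol can achieve full throughput, that is,~$B_t=o(t)$, at some positive rate. This is ruled out for~$\lambda>0.531$ in~\cite{GJKP04}, and we expect it to be impossible at every rate.
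The logarithm in our bound comes from the restarts. With fewer than~$t$ trials, we can afford to cover only~$O(\log t)$ slots in each.

A related question concerns the quantity that governs restarts in~\cite{Zam22}.
Let~$\Delta_b$ be the number of slots that a message born in slot~$b$ spends in the system.
Is there a protocol and a positive rate for which the geometric mean~$e^{\E[\ln\Delta_b]}$ stays bounded as~$b\to\infty$?

\end{document}
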